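# The weak fixed point property for scattered C(K) spaces and L₁-preduals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $C(\Omega)$ has the weak fixed point property if and only if the compact space $\Omega$ is scattered, and that it then has the property under every equivalent norm. This settles the case left open by a 1983 theorem of Elton, Lin, Odell and Szarek. More generally, an $L_1$-predual has the weak fixed point property if and only if it does not contain $\ell_1$.

## 1. Introduction

All spaces are real, subspaces are closed, and $\mathbb N=\{1,2,\dots\}$. A Banach space has the *weak fixed point property* (w-FPP) if every nonexpansive self-map of a nonempty weakly compact convex subset has a fixed point.

### Known results

Alspach [A] showed that $L_1[0,1]$ fails the w-FPP. Hence so does $C(\Omega)$ when $\Omega$ is not scattered. Maurey [M] proved the w-FPP for $c_0$. Elton, Lin, Odell and Szarek [ELOS] proved it for $C(\Omega)$, in the supremum norm, when $\Omega$ is compact metrizable and $\Omega^{(\omega)}=\emptyset$.

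The remaining case, scattered $\Omega$ with $\Omega^{(\omega)}\ne\emptyset$, begins with $C([0,\omega^\omega])$. Domínguez Benavides and Japón Pineda [DJ] record it as open and treat certain subspaces.

In 2026 the w-FPP was proved for all reflexive spaces [O]. An extension to spaces with the Radon–Nikodým property, presented in a note of Tanaka, is quoted in [B, §6]. Barroso [B] proved the w-FPP for spaces isomorphic to subspaces of $c_0$, of $c_0$-sums of Schur spaces, or of $c_0(\ell_p)$ with $p>(3+\sqrt5)/2$. His argument requires sums of weakly null vectors to grow slowly.

These results do not reach $C([0,\omega^\omega])$. That space fails the Radon–Nikodým property and contains a weakly null sequence with an $\ell_1$ spreading model.

### New results

**Theorem A.** Let $\Omega$ be compact Hausdorff. Then $C(\Omega)$ has the w-FPP if and only if $\Omega$ is scattered. In that case every Banach space isomorphic to a subspace of $C(\Omega)$ has the w-FPP.

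An *$L_1$-predual* is a Banach space whose dual is isometric to some $L_1(\mu)$. Let $\Delta$ be the Cantor set.

**Theorem B.** For an $L_1$-predual $X$ the following are equivalent.

1. $X$ has the w-FPP.
2. Every Banach space isomorphic to a subspace of $X$ has the w-FPP.
3. Every separable subspace of $X$ has separable dual.
4. $X$ contains no isomorphic copy of $\ell_1$.
5. $X$ contains no isometric copy of $C(\Delta)$.

In particular, every isometric predual of $\ell_1$ has the w-FPP under every equivalent norm.

Call a real function on a Banach space *locally weakly continuous* if every point is the centre of a ball on which the function is weakly sequentially continuous. Such a function is norm continuous. A *bump* is a function $b$ with bounded support and $b(0)\neq0$.

**Theorem C.** If every separable subspace of $X$ admits a locally weakly continuous bump, then $X$ has the w-FPP.

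This hypothesis passes to subspaces and is invariant under isomorphisms. It holds whenever $X$ has a continuous bump that locally depends on finitely many coordinates. Section 6 contains a short independent complement, which covers $c_0(\ell_p)$ for all $1<p<\infty$. We do not decide the w-FPP for general Asplund spaces.

### Method and credits

Casini, Miglierina and Piasecki [CMP] study an $\ell_1$-predual $X$ through the weak\* cluster points of the countable set $\operatorname{ext}B_{X^*}$. They use the radius $r^*(X)$ of this cluster set to describe the subspaces of $X$ and the stable weak\* fixed point property of $X^*$. The favourable case is a uniform gap, $r^*(X)<1$. The w-FPP of $X$ itself is not considered there.

No infinite-dimensional $C(\Omega)$ has a uniform gap. However, Fonf's reweighting of the extreme points [F] (see also [Ha]) always produces a *pointwise* gap between these functionals and their cluster points. We show that a pointwise gap is enough for the w-FPP.

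Section 3 arranges approximate fixed points on trees so that each child of a large node has little influence. Section 4 proves a compactness theorem for such families, and Section 5 uses it to extract a norm-convergent sequence of approximate fixed points. The resolvent estimates are classical, and the anchored iteration in Section 3 is modelled on Halpern's [H]. Weak limits of the outputs of trees of resolvents also appear in [O].

## 2. The pointwise gap, and Theorems A and B

**Lemma 1.** Suppose that $f_i\in B_{Z^*}$ for $i\in\mathbb N$, and that each $x\in Z$ satisfies $|f_i(x)|=\|x\|$ for some $i$. Then $Z$ has a locally weakly continuous bump.

*Proof.* Put $g_i=(1+1/i)f_i$ and $\nu(x)=\sup_i|g_i(x)|$. This is an equivalent norm, and $\nu(x)>\|x\|$ for $x\ne0$. Every weak\* cluster point $g$ of $(g_i)$ therefore satisfies $|g(x)|\le\|x\|<\nu(x)$ for $x\neq 0$. This is the pointwise gap.

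Fix $x\neq0$ and choose $N$ with $(1+1/N)\|x\|<\nu(x)$. The same inequality holds for all $y$ in a ball around $x$. On that ball $\nu(y)=\max_{i<N}|g_i(y)|$, which is weakly continuous. The function
$$b(x)=\min\{1,\max\{0,2-\nu(x)\}\}$$
equals $1$ near $0$, so it is the required bump. ∎

Replacing $|f_i(x)|$ by the norm of the $i$-th coordinate gives the same conclusion for $c_0$-sums of Schur spaces.

*Proof of Theorem B, assuming Theorem C.* We use two classical facts.

- Every separable subspace of an $L_1$-predual lies in a separable subspace that is an $L_1$-predual [La, §23].
- A separable $L_1$-predual with nonseparable dual contains $C(\Delta)$ isometrically [LL].

Assume (5), and let $E\subset X$ be separable. By these facts, $E$ lies in an $L_1$-predual $Z\subset X$ with separable dual. This gives (3).

Distinct extreme points of the unit ball of an $L_1$-space are at distance $2$, so $\operatorname{ext}B_{Z^*}$ is countable. By the Krein–Milman theorem, every element of $Z$ attains its norm on this set. Lemma 1 gives a locally weakly continuous bump on $Z$, and hence on $E$. Theorem C now gives (2).

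The implications (2)⇒(1) and (3)⇒(4) are immediate. Finally, $C(\Delta)$ contains every separable space isometrically, including $\ell_1$ and $L_1[0,1]$. Thus (4)⇒(5), and (1)⇒(5) by [A]. ∎

Theorem A follows, because $C(\Omega)$ is an $L_1$-predual and contains no copy of $\ell_1$ exactly when $\Omega$ is scattered [PS].

## 3. Trees of approximate fixed points

For a linearly ordered set $I$, define the set $\mathcal T(I)$ of *trees* recursively.

- Each $i\in I$ is a tree, consisting of one leaf with *label* $i$.
- If $k\ge1$ and $t_1,\dots,t_{2k}$ are trees such that all labels of $t_j$ precede all labels of $t_{j+1}$ for each $j$, then $(t_1,\dots,t_{2k})$ is a tree.

Thus trees are finite, every internal node has an even number of children, and labels increase strictly from left to right. Write $\min t$ for the least label of $t$.

Two members of $\mathcal T(I)$ are *$k$-neighbours* if one arises from the other by choosing a node with $2k$ children and replacing the subtree rooted at one of those children.

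**Definition.** Let $K$ be a subset of a Banach space. A map $c:\mathcal T(I)\to K$ is an *array on $I$* if there is a finite *exceptional set* $E\subset I$ such that $c$ is constant on the trees having a label in $E$, and
$$\|c(t)-c(t')\|\le 4/\sqrt k\qquad\text{whenever }t,t'\in\mathcal T(I\setminus E)\text{ are $k$-neighbours}. \tag{1}$$

Let $K$ be nonempty, closed and convex with $\operatorname{diam}K\le1$. Let $F:K\to K$ be nonexpansive, and put $\rho(x)=\|x-Fx\|$. For $\lambda>0$ and $a\in K$, the contraction principle gives a unique $R_\lambda a\in K$ with
$$(1+\lambda)R_\lambda a=a+\lambda F(R_\lambda a).$$
This equation and the nonexpansiveness of $F$ give
$$\|R_\lambda a-R_\lambda a'\|\le\|a-a'\|,\qquad \rho(R_\lambda a)\le1/\lambda,\qquad \|R_\lambda a-a\|\le\lambda\rho(a). \tag{2}$$

**Proposition 2.** There is an array $c:\mathcal T(\mathbb N)\to K$ with $\rho(c(t))\le1/\min t$ for all $t$.

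*Proof.* Put $\lambda_1=1$ and $\lambda_m=m\sum_{j<m}\lambda_j$ for $m\ge2$. The sequence is increasing and $\lambda_m\ge m$. Let $\Lambda(t)$ be the sum of $\lambda_j$ over the labels $j$ of $t$.

We define maps $G_t:K\to K$. For a leaf $m$, put $G_m=R_{\lambda_m}$. For $t=(t_1,\dots,t_{2k})$ and $a\in K$, put $p=1/\sqrt k$ and
$$y_{2k+1}=a,\qquad y_i=G_{t_i}\bigl(pa+(1-p)y_{i+1}\bigr)\quad(i=2k,\dots,k+1),\qquad G_ta=y_{k+1}.$$
The first $k$ children are ignored. They only ensure that the remaining labels exceed $k$.

Induction on $t$ shows that $G_t$ is nonexpansive and that
$$\rho(G_ta)\le1/\lambda_{\min t},\qquad \|G_ta-a\|\le\Lambda(t)\rho(a). \tag{3}$$
The first estimate holds because $G_ta$ lies in the range of $G_{t_{k+1}}$. The second follows from $\|y_i-a\|\le\|y_{i+1}-a\|+\|G_{t_i}a-a\|$.

Write $D(t,t')=\sup_a\|G_ta-G_{t'}a\|$. Suppose that $t'\in\mathcal T(\mathbb N)$ arises from $t=(t_1,\dots,t_{2k})$ by replacing $t_i$ with $t_i'$. We claim that
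$$D(t,t')\le\min\{D(t_i,t_i'),\,4p\}. \tag{4}$$

This is trivial for $i\le k$, so let $i>k$. Fix $a$, and let $y_j$ and $y_j'$ be the two iterations. They agree for $j>i$, and
$$\|G_ta-G_{t'}a\|\le(1-p)^{i-k-1}\|y_i-y_i'\|.$$
This gives the first bound in (4). For $i=2k$ it also gives the second, since
$$(1-p)^{k-1}\le\frac1{1+(k-1)p}\le\frac1{kp}=p.$$

For $k<i<2k$, put $m=\min t_{i+1}$. Then $m>k$, $\rho(y_{i+1})\le1/\lambda_m$, and $\Lambda(t_i)\le\lambda_m/m$. By (3),
$$\|y_i-y_{i+1}\|\le p\|a-y_{i+1}\|+\|G_{t_i}y_{i+1}-y_{i+1}\|\le p+1/m\le2p.$$
Likewise $\|y_i'-y_{i+1}\|\le2p$. This proves (4).

Now let $t,t'$ be any $k$-neighbours. Apply the second bound in (4) at the node whose child was replaced, and the first bound at each of its ancestors. We obtain $D(t,t')\le4/\sqrt k$. Hence, for any fixed $a_0\in K$, the map $c(t)=G_ta_0$ is the required array, with $E=\emptyset$. ∎

## 4. Tame topologies

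Throughout this section, $K$ is a nonempty weakly compact subset of a separable Banach space. Its weak topology is metrizable.

Put $P=K^{\mathbb N}$. Each topology on $K$ induces a product topology on $P$, to which we give the same name. In particular, "weak" and "norm" on $P$ are meant coordinatewise. We need the following standard fact.

**(PC)** Every nonempty weakly closed subset $Y$ of $P$, or of $K$, has a point at which the identity $(Y,\text{weak})\to(Y,\text{norm})$ is continuous.

To see this for $P$, fix $j,q\in\mathbb N$. Countably many weakly closed sets of the form $\{y\in Y:\|y_j-a\|\le1/q\}$ cover $Y$. By Baire's theorem, their relative weak interiors have dense union. Any point in the intersection of these unions, over all $j$ and $q$, has the required property. The proof for $K$ is the same.

A *multi-array on $I$* is a map $c=(c_j):\mathcal T(I)\to P$ whose coordinates are arrays. The exceptional set $E_j$ may depend on $j$.

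**Definition.** A topology $\mathcal O$ on $K$ is *tame* if:

- it is second countable, contains the weak topology, and is contained in the norm topology;
- for every multi-array $c$ on $\mathbb N$, there are trees $s_n$ with $\min s_n\ge n$ such that $c(s_n)$ converges in $(P,\mathcal O)$.

The weak topology is tame by compactness. To verify the second condition, it suffices to find an *$\mathcal O$-cluster point* of $c$: a point each of whose neighbourhoods contains values $c(t)$ with $\min t$ arbitrarily large.

The first lemma lets us treat a limit of trees as a new label.

**Lemma 3 (inserting a label).** Let $\mathcal O$ be tame and let $c$ be a multi-array on a countable linear order $I$. Extend the order to $I'=I\cup\{*\}$, where $*\notin I$. Suppose that $(i_n)$ is either a strictly increasing cofinal sequence in $\{i\in I:i<*\}$, or a strictly decreasing coinitial sequence in $\{i\in I:i>*\}$.

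Then there are trees $s_n\in\mathcal T(\{i_q:q\ge n\})$ and an extension of $c$ to a multi-array on $I'$, with the same exceptional sets, such that
$$c(t)=\mathcal O\text{-}\lim_n c(t[s_n])\qquad(t\in\mathcal T(I')). \tag{5}$$
Here $t[s]$ is $t$ with the leaf $*$ replaced by $s$, and $t[s]=t$ if $*$ does not occur in $t$.

*Proof.* Put $J=\{i_n:n\in\mathbb N\}$. Identify $\mathcal T(J)$ with $\mathcal T(\mathbb N)$ by relabelling $i_n$ as $n$ and, in the decreasing case, reflecting each tree. This identification preserves $k$-neighbours, so tameness applies to arrays on $J$.

For each $t\in\mathcal T(I')$ there is a finite set $J_t\subset J$ such that $t[s]\in\mathcal T(I)$ for all $s\in\mathcal T(J\setminus J_t)$. For each $j$, consider the map
$$s\longmapsto c_j(t[s])\qquad\bigl(s\in\mathcal T(J\setminus(J_t\cup E_j))\bigr).$$
It is constant if $t$ omits $*$ or has a label in $E_j$. Otherwise it satisfies (1), since substitution into $t$ preserves $k$-neighbours. Extending it by a constant gives an array on $J$.

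There are only countably many pairs $(t,j)$. Tameness therefore gives one sequence $(s_n)$ along which all these arrays converge. Define the extension by (5).

The extended $c_j$ is still constant on the trees having a label in $E_j$. If $t,t'\in\mathcal T(I'\setminus E_j)$ are $k$-neighbours, then for large $n$ the trees $t[s_n]$ and $t'[s_n]$ are $k$-neighbours in $\mathcal T(I\setminus E_j)$. Since $\mathcal O$-limits are weak limits, (1) passes to the limit by weak lower semicontinuity of the norm. ∎

**Lemma 4 (small jumps).** Let $\mathcal O$ be tame, let $\delta>0$, and let $\mathcal U$ be a countable family of relatively norm-open subsets of $K$. Suppose that
$$x\in U\in\mathcal U,\quad x_n\xrightarrow{\mathcal O}x,\quad \sup_n\|x_n-x\|\le\delta\quad\Longrightarrow\quad x_n\in U\text{ eventually}.$$
Then the topology $\mathcal O'$ generated by $\mathcal O\cup\mathcal U$ is tame.

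*Proof.* The first condition for tameness is clear. The hypothesis says that an $\mathcal O$-convergent sequence which stays within $\delta$ of its limit is $\mathcal O'$-convergent.

Let $c$ be a multi-array on $\mathbb N$, and choose $k$ with $4/\sqrt k\le\delta$. Take new labels with
$$\mathbb N<*_1<\dots<*_{2k}.$$
Insert them by Lemma 3 in the order $*_{2k},\dots,*_1$, each time using $\mathcal O$ and $i_n=n$. We show that $z=c((*_1,\dots,*_{2k}))$ is an $\mathcal O'$-cluster point of the original multi-array.

Let $W$ be a basic $\mathcal O'$-open neighbourhood of $z$, restricting only the coordinates $j\le N$. Let $m$ be any integer exceeding all elements of $E_1\cup\dots\cup E_N$. Suppose that $t_1,\dots,t_{q-1}\in\mathcal T(\mathbb N)$ have labels at least $m$, and that
$$t=(t_1,\dots,t_{q-1},*_q,\dots,*_{2k})$$
is a tree with $c(t)\in W$. This holds for $q=1$.

The most recently inserted label of $t$ is $*_q$. Thus (5) applies to $t$, with the sequence $(s_n)$ belonging to $*_q$. For large $n$, the tree $t[s_n]$ is a $k$-neighbour of $t$, so
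$$\|c_j(t[s_n])-c_j(t)\|\le\delta\qquad(j\le N).$$
These coordinates therefore converge in $\mathcal O'$. Hence $c(t[s_n])\in W$ for large $n$, and we take $t_q=s_n$ for such an $n\ge m$.

After $2k$ steps we obtain a tree in $\mathcal T(\mathbb N)$ with labels at least $m$ and value in $W$. ∎

The next lemma allows us to pass limit ordinals.

**Lemma 5 (increasing unions).** If $\mathcal O_1\subset\mathcal O_2\subset\cdots$ are tame, then the topology $\mathcal O$ generated by their union is tame.

*Proof.* Again the first condition is clear. Let $c$ be a multi-array on $\mathbb N$, and let $A_m$ be the $\mathcal O_m$-closure in $P$ of
$$\{c(t):t\in\mathcal T(\mathbb N),\ \min t\ge m\}.$$
Each $A_m$ is norm closed. A basic $\mathcal O$-open set is $\mathcal O_m$-open for all large $m$, so every point of $\bigcap_mA_m$ is an $\mathcal O$-cluster point of $c$. We prove that this intersection is nonempty.

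*Step 1: inserting $\omega_1$ labels.* Take symbols
$$l_{\alpha,m}\quad(0\le\alpha<\omega_1),\qquad r_{\alpha,m}\quad(1\le\alpha<\omega_1),$$
where $m\in\mathbb N$ and $l_{0,m}=m$. Call $\alpha$ the *stage* and $m$ the *level* of such a label. Order the $l$'s lexicographically and the $r$'s by the reverse of the lexicographic order. Put every $l$ below every $r$.

We extend $c$ recursively. At stage $\alpha\ge1$, choose ordinals $\beta_1\le\beta_2\le\dots<\alpha$ such that every $\beta<\alpha$ satisfies $\beta\le\beta_n$ eventually. Apply Lemma 3 as follows.

- First insert $r_{\alpha,1},r_{\alpha,2},\dots$ in this order. For $r_{\alpha,m}$, use the topology $\mathcal O_m$ and the increasing sequence $i_n=l_{\beta_n,n}$.
- Then insert $l_{\alpha,1},l_{\alpha,2},\dots$ in this order. For $l_{\alpha,m}$, use the topology $\mathcal O_m$ and the decreasing sequence $i_n=r_{\alpha,n}$.

Each new label lies above all the $l$'s and below all the $r$'s already present. The indicated sequences are therefore cofinal or coinitial, as required. Only countably many labels are present at each insertion. At limit steps we take unions. These are multi-arrays because trees are finite and the exceptional sets never change.

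If a tree $t$ contains an inserted label, then (5) applies to its newest label, and the trees $t[s_n]$ contain only older labels. We may therefore argue by transfinite induction on the newest label.

*Step 2: if all labels of $t$ have level at least $m$, then $c(t)\in A_m$.* For trees on $\mathbb N$ this holds by definition. Otherwise the newest label of $t$ has some level $m'\ge m$. The labels of the corresponding $s_n$ have level at least $n$, so by induction $c(t[s_n])\in A_m$ for large $n$. These points converge to $c(t)$ in $\mathcal O_{m'}$, and hence in $\mathcal O_m$. Thus $c(t)\in A_m$.

*Step 3: a density relation.* Let $Y_\alpha$ be the weak closure of the set of values $c(t)$ for which all labels of $t$ have stage at least $\alpha$. We claim that
$$Y_{\alpha+1}\subset\overline{A_m\cap Y_\alpha}^{\,w}\qquad(\alpha<\omega_1,\ m\in\mathbb N). \tag{6}$$

Fix $\alpha$ and $m$, and put $B=\{l_{\alpha,n}:n\ge m\}$. By Step 2, $c(\mathcal T(B))\subset A_m\cap Y_\alpha$. Let $B'$ consist of $B$ and all labels of stage greater than $\alpha$. It suffices to show that
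$$c(t)\in\overline{c(\mathcal T(B))}^{\,w}\qquad(t\in\mathcal T(B')).$$

This is trivial for $t\in\mathcal T(B)$. Otherwise the newest label of $t$ has stage greater than $\alpha$. By construction, the sequence $(i_n)$ used to insert that label lies eventually in $B'$. Hence $t[s_n]\in\mathcal T(B')$ for large $n$. The induction hypothesis and (5) prove the claim.

*Step 4: stabilization.* The sets $Y_\alpha$ are nonempty, decreasing and closed in the compact metrizable space $(P,\text{weak})$. Consequently $Y_\alpha=Y_{\alpha+1}=:Y$ for some $\alpha<\omega_1$. By (6), each $A_m\cap Y$ is weakly dense in $Y$.

Take $z\in Y$ as in (PC). Then $z$ belongs to the norm closure of each $A_m\cap Y$. Since the sets $A_m$ are norm closed, $z\in\bigcap_mA_m$. ∎

**Proposition 6.** Let $\mathcal O$ be tame and let $\varphi$ be a locally weakly continuous function. Then $\varphi|_K$ is continuous for some tame topology containing $\mathcal O$.

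*Proof.* We construct increasing tame topologies $\mathcal O_\xi$ and increasing relatively weakly open sets $V_\xi\subset K$ such that $\varphi|_{V_\xi}$ is $\mathcal O_\xi$-continuous. Start with $\mathcal O_0=\mathcal O$ and $V_0=\emptyset$. At a countable limit ordinal, take the union of the earlier sets and the topology generated by the earlier topologies. This topology is tame by Lemma 5.

Suppose that $Z=K\setminus V_\xi$ is nonempty. Take $z\in Z$ as in (PC). Choose $\delta>0$ such that $\varphi$ is weakly sequentially continuous on the closed ball $B(z,2\delta)$. Then choose a relatively weakly open set $W\subset K$ with $z\in W$ and $W\cap Z\subset B(z,\delta)$.

Let $x\in W$, and let $x_n\to x$ in $\mathcal O_\xi$ with $\|x_n-x\|\le\delta$. Then $x_n\in W$ eventually. Moreover, $\varphi(x_n)\to\varphi(x)$:

- if $x\in V_\xi$, this follows from the induction hypothesis, since $V_\xi$ is open;
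- if $x\in Z$, then $x$ and all the $x_n$ lie in $B(z,2\delta)$, and $x_n\to x$ weakly.

Thus Lemma 4 applies to the sets $W\cap\varphi^{-1}(J)$, where $J$ ranges over the open intervals with rational endpoints. Let $\mathcal O_{\xi+1}$ be the resulting tame topology, and put $V_{\xi+1}=V_\xi\cup W$.

The open sets $V_\xi$ increase strictly in a second countable space. The construction therefore stops at a countable ordinal, with $V_\xi=K$. ∎

## 5. Proof of Theorem C

Let $F:C\to C$ be nonexpansive, where $C\subset X$ is nonempty, weakly compact and convex. Fix $a_0\in C$ and put
$$C_0=\{a_0\},\qquad C_{n+1}=\overline{\operatorname{conv}}\,(C_n\cup F(C_n)),\qquad K=\overline{\textstyle\bigcup_nC_n}.$$
Then $K$ is separable, convex, weakly compact and $F$-invariant. Replace $X$ by the closed span of $K$, and multiply the norm by a constant so that $\operatorname{diam}K\le1$.

Let $b$ be a locally weakly continuous bump on $X$, rescaled to vanish outside the unit ball. For $q\in\mathbb N$ and $a$ in a countable norm-dense subset of $K$, put
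$$\varphi_{a,q}(x)=b(q(x-a)).$$
Starting from the weak topology, apply Proposition 6 to these functions one after another, and then apply Lemma 5. We obtain a tame topology on $K$ in which all the $\varphi_{a,q}$ are continuous.

For each $q$, the sets $\{x\in K:\varphi_{a,q}(x)\ne0\}$ are open in this topology and have diameter at most $2/q$. They cover $K$, because $b$ is nonzero near $0$. The tame topology is therefore the norm topology.

Let $c$ be the array of Proposition 2. By tameness, there are trees $s_n$ with $\min s_n\ge n$ such that $c(s_n)$ converges in norm to some $x\in K$. Since
$$\|c(s_n)-Fc(s_n)\|\le1/n,$$
we have $Fx=x$. This proves Theorem C, and with it Theorems A and B. ∎

## 6. A complement: asymptotically uniformly smooth spaces

An asymptotically uniformly smooth norm $|\cdot|$ has the following property, which is all we use. For every $\varepsilon>0$ there is $\tau>0$ such that
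$$\limsup_n|x+v_n|\le|x|+\varepsilon M\quad\text{whenever }v_n\to0\text{ weakly and }\sup_n|v_n|\le M\le\tau|x|. \tag{7}$$

**Theorem D.** If $X$ has an equivalent norm satisfying (7), then $X$ has the w-FPP in its given norm.

This applies to every space isomorphic to a subspace of $c_0(\ell_p)$, $1<p<\infty$. It thus removes the restriction $p>(3+\sqrt5)/2$ in [B, Corollary 5.4].

*Proof.* Suppose that $X$ fails the w-FPP. After scaling and translation, the classical minimal-set argument and the Goebel–Karlovitz lemma [GK] give a weakly compact convex set $K$ of diameter $1$ and a nonexpansive $F:K\to K$ such that:

- some weakly null sequence $(z_n)$ in $K$ satisfies $\rho(z_n)\to0$;
- $\|x_n\|\to1$ whenever $x_n\in K$ and $\rho(x_n)\to0$.

Normalize the equivalent norm so that $\|\cdot\|\le|\cdot|\le L\|\cdot\|$. Put $M=4L$, and take $\tau$ from (7) for $\varepsilon=1/(8M)$. Fix an integer $N>4(M/\tau+M)$, and put $\theta_j=8^{-j}$.

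Choose $\mu_N>0$ so that every $y\in K$ with $\rho(y)\le1/\mu_N$ has $\|y\|\ge1-\theta_N/8$. Define $\mu_{j-1}=\mu_j/\theta_j$ for $j=N,\dots,1$. Start with $y_0=R_{\mu_0}0$ and $S_0=0$.

Given $y_{j-1}$ with $\rho(y_{j-1})\le1/\mu_{j-1}$, put
$$w_n=R_{\mu_j}\bigl((1-\theta_j)y_{j-1}+\theta_jz_n\bigr).$$
By (2),
$$\|w_n-y_{j-1}\|\le2\theta_j,\qquad \limsup_n\|w_n-z_n\|\le1-\theta_j.$$
Pass to a subsequence converging weakly to a point $h_j$. Then $\|h_j\|\le1-\theta_j$, and the vectors $(w_n-h_j)/\theta_j$ are weakly null with $|\cdot|$-norm at most $M$.

Choose $y_j$ among the $w_n$, and put $S_j=S_{j-1}+(y_j-h_j)/\theta_j$. If $|S_{j-1}|\ge M/\tau$, then by (7) we can choose $y_j$ so that $|S_j|\le|S_{j-1}|+1/4$. Otherwise every choice gives $|S_j|\le M/\tau+M$. Hence
$$|S_N|\le M/\tau+M+N/4<N/2.$$

On the other hand, take $f\in X^*$ with $\|f\|=1$ and $f(y_N)=\|y_N\|$. For $1\le j\le N$,
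$$f(y_j)\ge1-\theta_N/8-2\sum_{i>j}\theta_i\ge1-\theta_j/2,$$
while $f(h_j)\le1-\theta_j$. Therefore $|S_N|\ge f(S_N)\ge N/2$, a contradiction. ∎
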